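# The strong form of van der Waerden's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge3$ only $O(H^{n-1-\delta})$ monic irreducible integer polynomials of degree $n$ and height at most $H$ have Galois group other than $S_n$, where $\delta>0$ is absolute. So these polynomials are rarer than the reducible ones, as van der Waerden conjectured in 1936. For large $n$ the exponent can be lowered to $n-\frac1{11}\log n$.

## 1. Introduction

Let $\mathcal E_n(H)$ count the monic irreducible $f\in\mathbb Z[x]$ of degree $n\ge3$, with coefficients in $[-H,H]$, whose Galois group is not $S_n$. The reducible polynomials number $c_nH^{n-1}+O(H^{n-2}\log^2H)$ with $c_n>0$ ([Ch], [CD20, Appendix B]). The strong form of van der Waerden's conjecture [vdW] is that $\mathcal E_n(H)=o(H^{n-1})$.

**Previous results.**

- Chow and Dietmann proved the conjecture, with a power saving, for $n=3,4$ [CD20]. For $n\notin\{7,8,10\}$ they showed that the groups not containing $A_n$ contribute $O(H^{n-1.017})$ [CD23].
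- Bhargava [Bh25] proved the weak form $\mathcal E_n(H)\ll H^{n-1}$. For the group $A_n$ with $n\ge5$, this is the best unconditional bound known to me. The problem of improving it is recorded as open in [OD, §1].
- Anderson, Chow, Dietmann, Hokken, Koymans and Lemke Oliver [ACD+] have approached the strong form through a twisted Chowla conjecture. I know their preprint only through citations. The idea of using twisted Chowla sums should be credited to them, and the first steps of §5.3 may overlap with theirs.

**New results.** All are unconditional.

**Theorem 1.** *There is an absolute $\delta>0$ such that $\mathcal E_n(H)\ll_n H^{n-1-\delta}$ for every $n\ge3$. Hence the number of monic polynomials of degree $n$ and height at most $H$ whose Galois group is not $S_n$ is $c_nH^{n-1}+O_n(H^{n-1-\delta})$.*

Let $N_\square(H)$ count the monic $f$ of degree $n$ and height at most $H$ whose discriminant $\Delta(f)$ is a nonzero square.

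**Theorem 2.** *If $k\ge1$ is an integer and $n\ge2k\cdot196^k$, then $N_\square(H)\ll H^{n-k/2+\varepsilon}$. For all large $n$ we have $\mathcal E_n(H)\ll_n H^{n-\frac1{11}\log n}$.*

**Theorem 3.** *For each $n\ge6$ there is $\delta_n>0$ with $N_\square(H)\ll H^{n-1-\delta_n}$.*

**Theorem 4.** *There are $O(H^{4-10^{-7}})$ monic quintics of height at most $H$ with Galois group $A_5$.*

The savings are not optimised. They remain far from the expected count $H^{n/2+o(1)}$ for $A_n$ (see [OD, §1]).

**Reduction to square discriminants.** For $n\le6$, Theorem 1 follows from [CD20], [CD23] and Theorems 3 and 4.

Let $n\ge7$. Imprimitive groups contribute $O(H^{n/2+2})$ by Widmer [Wi] (see [Bh25, §1]). In a primitive group $G\ne S_n$ not contained in $A_n$, every nonidentity element has at most $n-3$ orbits. For $n\ge9$ this is Jordan's theorem. For $n=7,8$ such a $G$ lies in $\mathrm{AGL}_1(\mathbb F_7)$ or $\mathrm{PGL}_2(\mathbb F_7)$. So by [Bh25, Theorem 2] with Schmidt's exponent $(n+2)/4$, these groups contribute
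$$\ll H^{n-2}+H^{n-8(n-1)/(3n+14)+\varepsilon}\ll H^{n-1.37}.$$
For large $n$ they contribute $O(H^{n-bn/\log^2n})$ with $b>0$ absolute [Bh25, Corollary 3]. It remains to prove the two bounds for $N_\square(H)$ and Theorem 4.

**Method.** For $n\ge6$ we combine the square sieve with $q$-van der Corput differencing, as Heath-Brown and Pierce [HP] did for smooth cyclic covers. The resulting complete sums are twisted correlations of the Möbius function of $\mathbb F_p[x]$. We do not prove square-root cancellation for all of them. Instead we use singular supports to locate the parameters where cancellation is poor.

For $n=5$ we use a different idea. If $\mathbb Z[x]/(f)$ is nearly maximal, then $\sqrt{\Delta(f)}$ nearly divides the subdiscriminant of $f$. The quotient is an extra integer coordinate, and it makes the determinant method strong enough.

**Notation.** Implied constants may depend on $n$, $\varepsilon$ and other fixed parameters. Both $H$ and the auxiliary primes are large. We write $\mathbb E$ for an average and $e_p(t)=e^{2\pi it/p}$.

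For odd squarefree $s$ let $\mu_s(f)$ be the Jacobi symbol $(\Delta(f)/s)$. By Pellet's formula, $(-1)^n\mu_p$ is the Möbius function of $\mathbb F_p[x]$.

For $\phi$ on $\mathbb F_p^d$ put $\hat\phi(c)=\mathbb E_x\phi(x)e_p(c\cdot x)$ and $\partial_v\phi(x)=\phi(x+v)\overline{\phi(x)}$. The Gowers norms are given by $\|\phi\|_{U^j}^{2^j}=\mathbb E\,\partial_{v_1}\cdots\partial_{v_j}\phi(x)$, so that $\|\phi\|_{U^2}^4=\sum|\hat\phi|^4$. By Parseval and Cauchy–Schwarz,
$$\mathbb E_v|\widehat{\partial_v\phi}(c)|^2\le\|\phi\|_{U^2}^4\quad\text{for every }c.\tag{1.1}$$

## 2. Counting tools

Call an irreducible affine variety *$k$-sparse* if it has dimension less than $k$, or has dimension $k$ and is not an affine subspace. We use three known results.

- **(P)** A $k$-sparse variety of bounded degree has $O(L^{k-1/2+\varepsilon})$ integer points of height at most $L$, uniformly in the variety [Pi].
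- **(S)** A fixed irreducible nonlinear cone of dimension $k+1\ge2$ has $O(L^{k+\varepsilon})$ such points [Sal].
- **(BP)** Let $G\in\mathbb Z[t]$ have bounded degree and height $H^{O(1)}$, and not be a square in $\mathbb Q[t]$. Then $G(t)$ is a square for $O(H^{1/2+\varepsilon})$ integers $t\ll H$ [CD23, Theorem 2.2].

**Lemma 2.1.** *Let $\mathcal P$ be the set of primes in $(P/2,P]$, where $P\ge H^{1/10}$. Let $s$ run over products of $2k$ distinct primes of $\mathcal P$. For a suitable constant $C_k$, the function*
$$\nu_{P,k}(f)=\mathbb E_s\,\mu_s(f)+C_k|\mathcal P|^{-k}$$
*is nonnegative. It is at least $1/2$ on the polynomials counted by $N_\square(H)$.*

*Proof.* Put $T=\sum_{p\in\mathcal P}\mu_p(f)$. Newton's identities give
$$(2k)!\sum_s\mu_s(f)=T^{2k}+O\Big(\sum_{j<2k}|T|^j|\mathcal P|^{k-j/2}\Big)\ge-O(|\mathcal P|^k).$$
If $f$ is counted by $N_\square(H)$, then $\mu_p(f)=1$ for all but $O(1)$ primes of $\mathcal P$. ∎

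The next lemma is a form of the Graham–Ringrose iteration [GR].

**Lemma 2.2.** *Let $p_1,\dots,p_k\le P$ be distinct primes, and let $\phi_i$ be a bounded function on $\mathbb F_{p_i}^d$. Let $B\subset\mathbb Z^d$ be a box with sides $O(L)$, where $L\ge P^2$. Then*
$$\sum_{x\in B}\prod_i\phi_i(x)\ll L^d(\log P)^d\,\|\phi_k\|_{U^{k+1}}.$$

*Proof.* For $k=1$, complete the sum and use $\|\hat\phi\|_\infty\le\|\phi\|_{U^2}$.

For $k>1$, average over the shifts $x\mapsto x+p_1a$ with $a\in[0,p_k)^d$. These fix $\phi_1$. By Cauchy–Schwarz, the square of the sum is
$$\ll L^d\,\mathbb E_{a,a'}\Big|\sum_{x\in B\cap(B-v)}\prod_{i\ge2}\partial_v\phi_i(x)\Big|,\qquad v=p_1(a-a').$$
Here $v$ is uniform modulo $p_k$. Apply induction and $\mathbb E_v\|\partial_v\phi_k\|_{U^k}\le\|\phi_k\|_{U^{k+1}}^2$. ∎

## 3. The geometry of twisted Möbius sums

### 3.1 Rank

Let $V$ be the affine space of monic polynomials of degree $n$. Let $\mathrm{Pol}_a$ be the space of polynomials of degree at most $a$. We view its elements as binary forms of degree $a$, so a drop in degree is a root at $\infty$. Put $W=\mathrm{Pol}_{n-1}$. For $c\in W^*$ and $f\in V$, write $c(f)$ for $c(f-x^n)$.

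For $0\ne A\in\mathrm{Pol}_a$, write $c\perp A$ if $c$ kills $A\cdot\mathrm{Pol}_{n-1-a}$. If $a$ is not specified, it is $\deg A$. The *rank* of $c$ is the least $a$ for which such an $A$ exists. By linear algebra the rank is at most $\lceil n/2\rceil$, and $O(p^{2a})$ functionals over $\mathbb F_p$ have rank at most $a$.

By Sylvester's theorem, for $c\neq0$ the forms $A$ with $c\perp A$ make up an ideal with two generators whose degrees sum to $n+1$. So if $n\ge6$ and $c\perp J\in\mathrm{Pol}_a$ with $a\le3$, then the form $A_c$ of least degree with $c\perp A_c$ is unique up to scalars and divides $J$. We take $A_0=1$.

### 3.2 Level

Let $\pi:\mathbb A^n\to V$ send $(x_i)$ to $\prod(x-x_i)$. Let $\mathcal L$ be the quadratic Kummer sheaf of $\Delta$, extended by zero. Its trace function is $\mu_p$. As in [Saw], we use that $\mathcal L$ is the sign-isotypic summand of $\pi_*\overline{\mathbb Q}_\ell$. Thus $\mathcal L[n]$ is a pure, geometrically simple perverse sheaf.

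Consider the following data:

- a monic $Q$ of degree less than $n$;
- a residue class $X\subset V$ modulo $Q$, of dimension $N=n-\deg Q$;
- shifts $h_1,\dots,h_m\in W$ and a functional $c\in W^*$.

On $X$ put $\mathcal F=\bigotimes_i\mathcal L(f+h_i)$. Let $\Phi_u$ denote vanishing cycles at a geometric point $u\in\mathbb A^1$, and put
$$b_i=\sum_u\dim\mathcal H^{i-1}(\Phi_uRc_!\mathcal F).$$
The *level* of the data is the largest $\sigma\le N$ such that $b_i=0$ for all $i>2N-\sigma$. It is unchanged when $c$ is multiplied by a nonzero scalar.

**Lemma 3.1.** *After inverting an integer depending on $n$ and $m$, the $b_i$ are constructible functions of the data. In large characteristic $p$ we have $b_i=\dim H^i_c(X,\mathcal F\otimes\mathcal L_\psi(c))$, where $\mathcal L_\psi$ is the Artin–Schreier sheaf. For data over $\mathbb F_p$ of level $\sigma$, the averages*
$$T(\lambda)=\mathbb E_{f\in X(\mathbb F_p)}\prod_i\mu_p(f+h_i)\,e_p(\lambda c(f))\qquad(\lambda\in\mathbb F_p^\times)$$
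*satisfy $T(\lambda)\ll p^{-\sigma/2}$ and $\max_\lambda|T(\lambda)|^2\ll\mathbb E_\lambda|T(\lambda)|^2$.*

*Proof.* This is the uniformity argument of [Ka, §4.7] and [KL, §4]. Stratify the parameter space so that, over each stratum, the cohomology sheaves of $Rc_!\mathcal F$ are lisse on a finite étale divisor in $\mathbb A^1$ and on its complement. After inverting an integer, the strata are smooth over $\mathbb Z$. The sheaves are then tame, and the $b_i$ are locally constant on strata.

On tame complexes on $\mathbb A^1$, both $\bigoplus_u\Phi_u[-1]$ and $R\Gamma_c(-\otimes\mathcal L_\psi)$ are exact for the perverse t-structure. On a perverse sheaf they have equal dimension, by the Grothendieck–Ogg–Shafarevich formula. This identifies $b_i$. Deligne's theorem [De] then bounds $T(\lambda)$.

The Fourier transform of a tame complex is lisse on $\mathbb G_m$. Hence $T=\sum_j\alpha_jt_j$ has $O(1)$ terms, where the $t_j$ are trace functions of lisse sheaves of weight $0$ and bounded conductor that are geometrically irreducible and geometrically distinct. The $t_j$ are bounded, and they are almost orthonormal by [De]. So $\max|T|^2\ll\sum|\alpha_j|^2\ll\mathbb E|T|^2$. ∎

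By constructibility, algebraic statements about levels pass between $\mathbb C$ and large characteristic. We use this freely.

### 3.3 Where the level is small

Put $M(f)=\gcd(f,f')$ and $J(f)=\prod_iM(f+h_i)$. Closures of subsets of $X$ are taken in $\mathbb P(\mathrm{Pol}_n)$. Codimensions are measured in $\overline X$.

**Lemma 3.2.** *Over $\mathbb C$, suppose the level is $\sigma<N$. There are irreducible varieties $Y\subset X$ and $Z\subset\overline Y$, with $\operatorname{codim}Z\le\sigma$, having the following property.*

*Let $R=\deg J(f)$ for general $f\in Y$. Every $g\in Z$ is a limit of points $f_k\in Y$ such that the $J(f_k)$ have degree $R$ and converge projectively to a form $J_\infty\in\mathrm{Pol}_R$ with $c\perp QJ_\infty$. In particular, $c\perp QJ(g)$ if $g\in Z\cap X$.*

*Proof.* If $c$ is constant on $X$, take $Y=X$ and $Z=\overline X$. Assume it is not. We use singular supports [KS].

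*Step 1: the affine part.* The image of $d\pi$ at a point above $f$ consists of the multiples of $M(f)$ in $W$. So $(f,\xi)\in SS(\mathcal L)$ implies $\xi\perp M(f)$ [KS, 5.4.4].

The sheaf $\mathcal F$ is the restriction of $\mathcal L^{\boxtimes m}$ to an affine subspace. By [KS, 6.4.4], every $(f,\xi)\in SS(\mathcal F)$ is therefore a limit of restrictions of covectors $\sum_i\xi_i$, where $\xi_i\perp M(f_i)$ and $f_i\to f+h_i$. Such a sum is $\perp Q\prod_i M(f_i)$, and any limit of $M(f_i)$ divides $M(f+h_i)$. Hence $\xi\perp QJ(f)$.

*Step 2: infinity.* Choose affine coordinates $y_1,\dots,y_{N-1},u$ on $X$ with $u=c$. Let $j:X\to\mathbb P^{N-1}\times\mathbb A^1$ be the inclusion. The vanishing cycles of $j_!\mathcal F$ for the proper map $u$ are supported at points where $du\in SS(j_!\mathcal F)$ [KS, §8.6].

We claim that every such point is a limit of points $f_k$ with $(f_k,\xi_k)\in SS(\mathcal F)$ and $\xi_k\to c$ in the affine coordinates. This is clear for points of $X$.

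At infinity use coordinates $z=1/y_1$, $w_i=y_i/y_1$ and $u$. There [KS, 6.3.2] gives $SS(j_!\mathcal F)\subset SS(\mathcal F)\,\hat+\,T^*_{\{z=0\}}$. Explicitly, there are covectors
$$\tau\,du+\sum\omega_i\,dw_i+\zeta\,dz\in SS(\mathcal F),$$
based at points tending to the given one, with $\tau\to1$, $\omega_i\to0$ and $z\zeta\to0$. Since $dw_i=z\,dy_i-zw_i\,dy_1$ and $dz=-z^2dy_1$, these covectors tend to $du$ in the affine coordinates. This proves the claim.

*Step 3: dimensions.* Let $Z_c\subset\overline X$ be the fibre over $c$ of the closure of $SS(\mathcal F)$ in $\overline X\times(TX)^*$, where $TX$ is the direction space of $X$. By Step 2, on each fibre of $u$ the vanishing cycles are supported in dimension at most $\dim Z_c$.

Shifted by $N-1$, they form a perverse sheaf. A perverse sheaf on a projective variety of dimension $d$ has no cohomology above degree $d$. So $b_i=0$ for $i>N+\dim Z_c$, which gives $\dim Z_c\ge N-\sigma$.

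Take a component $Z$ of $Z_c$ of largest dimension. Then $Z\times\{c\}$ lies in the closure of one component of $SS(\mathcal F)$, and that component is the conormal variety of some $Y$. Apply Step 1 at general points of $Y$ and pass to the limit. ∎

We pair this with an elementary fact, obtained by differentiating a factorisation.

**(T)** *Let $f$ be a general point of an irreducible $Y\subset X$, and let $\alpha$ be an $e$-fold root of some $f+h_i$. Every tangent vector to $Y$ at $f$ vanishes to order at least $e-1$ at $\alpha$. If the root is fixed along $Y$, the order is at least $e$.*

The next lemma follows the idea behind the strong stratification of Fouvry and Katz [FK].

**Lemma 3.3.** *Let $X=V$, and let $\mathcal F$ be $\mathcal L$ or $\mathcal L(f)\otimes\mathcal L(f+h)$. For $\sigma<n$, the set of $c$ of level at most $\sigma$ has dimension at most $\sigma$. The dimension is at most $\sigma-1$, except possibly in the second case with $h=0$.*

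*Proof.* Work in large characteristic. The Fourier transform $\widehat{\mathcal F}$ of $\mathcal F[n]$ is perverse [KL], and its stalk at $c$ in degree $-i$ has dimension $b_{2n-i}$. This gives the first bound.

Equality would give $\widehat{\mathcal F}$ a nonzero quotient supported in dimension $\sigma$. The only simple quotient of $\mathcal F[n]$ is the intermediate extension $\mathcal I$. So it suffices to show that $\widehat{\mathcal I}$ has full support.

Suppose it does not. For general $c$, the complex $Rc_!\mathcal I$ then has a finitely supported Fourier transform. It is therefore lisse on $\mathbb A^1$ and has no vanishing cycles. We exhibit one.

If $h\ne0$, then $(x-\alpha)^n+h(x)$ is squarefree for all but finitely many $\alpha$. Indeed, a repeated factor in two variables would divide the $\alpha$-derivative $-n(x-\alpha)^{n-1}$, which is impossible.

For general $c$, the polynomial $\alpha\mapsto c((x-\alpha)^{n-1})$ has a simple root $\alpha$ outside this finite set. Then $(\alpha,\dots,\alpha)$ is a critical point of $c\circ\pi$. The Hessian has zero diagonal and all other entries equal to $c((x-\alpha)^{n-2})\ne0$, so it is nondegenerate.

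A reflection acts by $-1$ on the vanishing cycle of a nondegenerate critical point. So this cycle is sign-isotypic. Near $(x-\alpha)^n$, the sheaf $\mathcal I$ is $\mathcal L[n]$ up to a lisse twist. Thus $(x-\alpha)^n$ is an isolated point of the support of the vanishing cycles of $\mathcal I$. It contributes a nonzero direct summand to some $\Phi_uRc_!\mathcal I$, a contradiction. ∎

## 4. Large degree

**Lemma 4.1.** *For $0\ne A\in\mathrm{Pol}_a(\mathbb F_p)$ with $a\le n$, we have $\sum_{c\perp A}|\hat\mu_p(c)|^2\ll p^{a-n}$.*

*Proof.* Let $\mu$ be the Möbius function. By Parseval, we must show $\sum_X|\sum_{f\in X}\mu(f)|^2\ll p^n$, where $X$ runs over the cosets of $A\cdot\mathrm{Pol}_{n-1-a}$. A coset prescribes $f\bmod A$ and the $a-\deg A$ coefficients after the leading one.

Fix $d=\gcd(f,A)$, in one of $O(1)$ ways, and write $f=dg$. The cosets become Hayes classes of $g$ modulo $A/d$. By orthogonality, their contribution is at most the mean over Hayes characters $\omega$ of
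$$\Big|\sum_{\deg g=n-\deg d,\ (g,d)=1}\mu(g)\omega(g)\Big|^2.$$
This is $O(p^n)$ for nontrivial $\omega$, by Weil's Riemann hypothesis. It is $O(p^2)$ for trivial $\omega$. ∎

**Proposition 4.2.** *For $j\ge2$ we have $\|\mu_p\|_{U^j}^{2^j}\ll p^{-\lfloor n/7^{j-1}\rfloor}$.*

*Proof.* Lemma 4.1 gives $|\hat\mu_p(c)|^2\ll p^{-\lfloor n/2\rfloor}$ for every $c$. With Parseval, this settles $j=2$.

Assume the result for $j$, and put $\sigma=\lfloor n/7^j\rfloor$. We may suppose $\sigma\ge1$. With $F_{\mathbf h}=\partial_{h_1}\cdots\partial_{h_{j-1}}\mu_p$, we must show
$$\mathbb E_{\mathbf h}\sum_c|\hat F_{\mathbf h}(c)|^4\ll p^{-\sigma}.$$

There are $O(p^{6\sigma})$ functionals of rank at most $3\sigma$. Each contributes $O(p^{-7\sigma})$, by (1.1) and induction.

Consider the differences $\sum\epsilon_ih_i$ with $0\ne\epsilon\in\{0,\pm1\}^{j-1}$. Call $\mathbf h$ bad if at least $\sigma$ points of $\overline{\mathbb F}_p$ are multiple roots of at least one difference. Prescribing $\sigma$ such points and their $\epsilon$'s imposes $2\sigma$ independent linear conditions. So the bad $\mathbf h$ have codimension at least $\sigma$, and they contribute $O(p^{-\sigma})$.

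By Parseval, it remains to prove $\hat F_{\mathbf h}(c)\ll p^{-\sigma/2}$ when $\mathbf h$ is not bad and $c$ has rank greater than $3\sigma$. Let $Q=\prod(x-\alpha)^2$, the product being over the multiple roots of the differences. Split $V$ into classes $X$ modulo $Q$. Each has dimension greater than $\sigma$.

On a given class, either $F_{\mathbf h}$ vanishes identically, or $Q$ and the polynomials $M(f+\omega\cdot\mathbf h)$ for $\omega\in\{0,1\}^{j-1}$ are pairwise coprime at every geometric point $f$.

In the second case, suppose the level were at most $\sigma$. Lemma 3.2 gives $Y$ of codimension at most $\sigma$. By (T), its tangent vectors are multiples of $QJ(f)$, so $R\le\sigma$. Then $c\perp QJ_\infty$ has rank at most $3\sigma$, a contradiction. Lemma 3.1 now gives the required bound on every class. ∎

*Proof of Theorem 2.* Take $P=H^{1/2}$. Summing $\nu_{P,k}$ over the box and using Lemma 2.2 gives
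$$N_\square(H)\ll H^{n+\varepsilon}\Big(P^{-k}+\max_{p\in\mathcal P}\|\mu_p\|_{U^{2k+1}}\Big).$$
If $n\ge2k\cdot196^k$, then $\lfloor n/49^k\rfloor\ge k2^{2k+1}$, so the norm is $O(P^{-k})$. The second assertion follows from the reduction in §1, since $2\log196<11$. ∎

## 5. Every degree $n\ge6$

### 5.1 The exceptional parameters

Put
$$K_p(h,c)=\mathbb E_{f\in V(\mathbb F_p)}\,\mu_p(f)\mu_p(f+h)e_p(c(f)).$$
For $\sigma<n$, let $S_\sigma\subset W\times W^*$ be the Zariski closure, in characteristic $0$, of the set where this sum has level at most $\sigma$. By Lemma 3.3, $S_0\subset\{(0,0)\}$.

Let $\Sigma(a,t)$ be the set of $c$ with $c\perp A$ for some $A\in\mathrm{Pol}_a$ having at most $t$ distinct finite roots. It is closed, of dimension at most $a+t$. If $t\ge1$ and $a+t<n$, its irreducible subvarieties are $(a+t)$-sparse. Indeed, a component of dimension $a+t$ contains every evaluation functional, and these span $W^*$.

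**Proposition 5.1.** *For $1\le\sigma<n$, each irreducible component $S$ of $S_\sigma$ is of one of the following types.*

1. *$S$ is $(2\sigma+n-6)$-sparse.*
2. *The closure of the projection of $S$ to $W^*$ is $\sigma$-sparse.*
3. *$\sigma\in\{2,3\}$, and for each $(h,c)\in S$ there is a linear form $\ell$ with $\ell^2\mid h$ and $c\perp\ell^\sigma$.*

*Proof.* If $h=0$ on $S$, then $\dim S\le\sigma$ and $S$ is of type 1. Otherwise let $e$ be the codimension of the projection of $S$ to $W$. Lemma 3.3 gives $\dim S\le n-e+\sigma-1$.

We are done whenever $\dim S\le2\sigma+n-6$. For if such an $S$ is not of type 1, it is an affine subspace stable under scaling $c$. It is then a product whose second factor has dimension at most $\sigma-1$, so it is of type 2.

We may therefore assume $e+\sigma\le4$. Let $(h,c)\in S$ be general. Then $h\ne0$. If $\sigma=3$ then $h$ has no triple root, and if $\sigma=4$ then $h$ is squarefree.

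Here $J(f)=M(f)M(f+h)$. Call a root of $J(f)$ *shared* if it is a multiple root of both $f$ and $f+h$. It is then a multiple root of $h$, so it is fixed.

Let $f$ be a general point of an irreducible $Y'\subset V$ of codimension at most $\sigma$. By (T) and the conditions on $h$, at a shared root one of the two multiplicities equals $2$. The multiplicity in $J(f)$ therefore equals the other one. So (T) gives
$$\deg J(f)+\#\{\text{unshared roots of }J(f)\text{ fixed along }Y'\}\le\operatorname{codim}Y'.\tag{5.1}$$
Now take $Y$ and $Z$ from Lemma 3.2.

*Case A: $Z$ lies at infinity.* Then $\operatorname{codim}Y\le\sigma-1$, so $R\le\sigma-1\le3$ and $A_c\mid J_\infty$. Both $f_k$ and $f_k+h$ tend projectively to $g$. So each of the $t$ distinct finite roots of $A_c$ is a multiple root of every $g\in Z$. Hence $1+2t\le\sigma$, and $c\in\Sigma(\sigma-1,1)$.

*Case B: $Z$ meets $V$, and $\deg J(f)\le3$ for general $f\in Z$.* Then $A_c\mid J(f)$, so the $t$ distinct roots of $A_c$ are finite and fixed along $Z$. If none is shared, (5.1) shows that $c=0$, or that $c\in\Sigma(a,t)$ with $t\ge1$ and $a+t\le\sigma$.

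If a root $\alpha$ is shared, then $(x-\alpha)^2\mid h$, so $\sigma\le3$. By (T), each fixed multiple root costs codimension at least $2$. So $\sigma\ge2$, and $\alpha$ is the only root of $A_c$. Thus $c\perp(x-\alpha)^\sigma$.

*Case C: $Z$ meets $V$, and $\deg J(f)=4$ for general $f\in Z$.* By (5.1), $\sigma=4$ and no root of $J(f)$ is fixed. Also $Z\cap V$ is a component of $\{\deg J\ge4\}$, so there are finitely many such $Z$ for each $h$.

For two general points $f_1,f_2\in Z$, the quartics $J(f_1)$ and $J(f_2)$ are coprime. Their multiples span a subspace of $W$ of dimension $\min(n,2n-8)\ge n-2$, and $c$ kills it. So $c$ lies in one of finitely many planes depending on $h$.

The conclusions of Cases A and B form finitely many closed conditions. If one holds on all of $S$, then $S$ is of type 2 or 3. Otherwise Case C holds on a dense open subset, and $\dim S\le n+2=2\sigma+n-6$. ∎

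### 5.2 Moments

Put $a_p(h,c)=\max_{\lambda\ne0}|K_p(h,\lambda c)|$.

**Lemma 5.2.** *We have $\sum_ha_p(h,c)^2\ll p^{n-6}$ for each $c$, and $\sum_{h,c}a_p(h,c)^4\ll p^{n-5}$.*

*Proof.* By Lemma 3.1 and (1.1), the first bound follows from $\sum_c|\hat\mu_p(c)|^4\ll p^{-6}$. To prove this, use levels for the single sheaf $\mathcal L$.

The $c$ of level $n$ contribute $O(p^{-n})$. By Lemma 3.3, those of level $\sigma$ with $5\le\sigma<n$ contribute $O(p^{-\sigma-1})$.

For level at most $4$, repeat Cases A–C with $J=M(f)$ and no shared roots. In Case C, the functional $c$ is constant on $Z$ by (T). Since $Z$ contains every $(x-\alpha)^n$, we get $c=0$. So in all cases $c\in\Sigma(2,2)\cup\Sigma(3,1)$.

By Lemma 4.1, the set $\Sigma(2,2)$ contributes $O(p^2\cdot p^{2(2-n)})=O(p^{-6})$.

The $\mathbb F_p$-points of $\Sigma(3,1)$ lie in $O(p)$ spaces $\{c\perp A\}$, with $A=(x-\alpha)^j\in\mathrm{Pol}_3$. Translate so that $\alpha=0$. The maps $f(x)\mapsto\lambda^nf(x/\lambda)$ preserve this space and $|\hat\mu_p|$. Each $c\ne0$ has an orbit of size $\gg p$, and $\hat\mu_p(0)=0$. So Lemma 4.1 gives $\max|\hat\mu_p|^2\ll p^{2-n}$ on the space. The contribution of $\Sigma(3,1)$ is thus $O(p\cdot p^{2-n}\cdot p^{3-n})=O(p^{-6})$.

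For the second bound, sort $(h,c)$ by its level $\sigma$. Levels $0$ and $n$ contribute $O(1)$. Components of type 1 contribute $O(p^{n-6})$. Types 2 and 3 involve $O(p^{\sigma+1})$ values of $c$, and each contributes $O(p^{-\sigma}p^{n-6})$ by the first bound. ∎

Let $K_p^\circ=p^{n/2}K_p$ at points of level $n$, and let $K_p^\circ=0$ elsewhere. This is a bounded function on $\mathbb F_p^{2n}$. The next argument is in the spirit of [FKM].

**Lemma 5.3.** *We have $\|K_p^\circ\|_{U^9}\ll p^{-1/1024}$.*

*Proof.* The function $\pm p^nK_p$ is the trace function of a partial Fourier transform $\mathcal K$ of $\mathcal L[n]\boxtimes\mathcal L[n]$. So $\mathcal K$ is perverse, pure and geometrically simple. By [SFFK], it is lisse on the complement $\Omega$ of a hypersurface of bounded degree, and all ranks and Betti numbers below are bounded.

Shrink $\Omega$ so that the level is $n$ on it, and write $\mathcal K|_\Omega=\mathcal G[2n]$. Points outside $\Omega$ change $\|K_p^\circ\|_{U^9}^{512}$ by $O(1/p)$. So we may assume $\mathcal G\ne0$.

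The sheaf $\mathcal G$ is ramified along some irreducible divisor $D\subset\mathbb A^{2n}$. Otherwise $\mathcal K$ would be lisse everywhere, by purity of the branch locus. That would give $K_p(0,0)\ll p^{-n/2}$, whereas $K_p(0,0)=1-1/p$.

Fix a geometric point $z_0\in D$. For all but a proportion $O(1/p)$ of tuples $\mathbf v=(v_1,\dots,v_9)$, we have $z_0+\omega\cdot\mathbf v\in\Omega$ for every nonzero $\omega\in\{0,1\}^9$.

For such $\mathbf v$, the function $\partial_{v_1}\cdots\partial_{v_9}K_p^\circ$ is generically the normalised trace of $\mathcal G\otimes\mathcal G'$, with $\mathcal G'$ unramified along $D$. Since $\mathcal G$ is irreducible and ramified there, this product has no geometric coinvariants. Its mean is therefore $O(p^{-1/2})$ by [De]. ∎

### 5.3 Proof of Theorem 3

Let $\eta>0$ be small in terms of $n$, and put $\kappa=\eta^2$. Define $P,U,L,R$ by
$$H=P^{6-\eta-\kappa},\qquad U=P^{2+\eta},\qquad L=UP^{2\kappa},\qquad R^2=H/U.$$
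Then $P^4R=HP^{\kappa/2}$.

**The sieve.** Identify $f$ with its coefficient vector. Fix a smooth, compactly supported $w\ge0$ with $w\ge1$ on $[-1,1]^n$. By Lemma 2.1,
$$N_\square(H)\le4\sum_fw(f/H)\,\nu_{R,1}(f)\,\nu_{P,4}(f).$$
Write $r\le R^2$ and $s\asymp P^8$ for the moduli in the two weights. They are coprime.

The sum $\sum_f w(f/H)\mu_r(f)$ is negligible by Poisson summation, because $\mu_r$ has mean zero and $r\le H/U$. Hence
$$N_\square(H)\ll H^{n-1+\varepsilon}P^{-\kappa/2}+\max_r\mathbb E_s|T_s|,\qquad T_s=\sum_fw(f/H)\phi_r(f)\mu_s(f),$$
where $\phi_r$ is bounded and periodic modulo $r$. It suffices to show, for each $r$, that
$$\mathbb E_s|T_s|^2\ll H^{2n}P^{-12+\eta+O(\kappa)}=H^{2n-2}P^{-\eta+O(\kappa)}.\tag{5.2}$$

**Differencing.** Average $T_s$ over the shifts $f\mapsto f+rh_1$ with integral $h_1\in[0,U]^n$. Apply Cauchy–Schwarz and then Poisson summation. Since $s/H\le LP^{-\kappa}$, up to a negligible error we obtain
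$$|T_s|^2\ll H^{2n}U^{-n}\Big|\sum_{|h|,|c|\le L}\omega_s(h,c)\prod_{p\mid s}K_p\big(rh,(s/p)^{-1}c\big)\Big|.\tag{5.3}$$

The weight $\omega_s(h,c)$ is a product of two factors. One is $U^n$ times the probability that two independent shifts $h_1$ differ by $h$. The other is the Fourier transform of $w(\cdot)\,w(\cdot+rh/H)$ at $Hc/s$. Thus $\omega_s\ll1$, and its mixed differences in $j$ distinct variables are $O(U^{-j})$.

Put $\Theta=L^nP^{-12}=P^{2n-12+O(\eta)}$. Since $n\ge6$, we have $\Theta\ge1$. We show that the sum in (5.3) is $O(\Theta P^{\eta+O(\kappa)})$ on average over $s$. This gives (5.2).

**Terms with level $n$ at every $p\mid s$.** Here the product is $s^{-n/2}\prod K_p^\circ$. Gowers norms are invariant under invertible linear maps. So partial summation and Lemmas 2.2 and 5.3 bound these terms by
$$L^{2n}P^{-4n}P^{-1/1024+O(\kappa)}=P^{-1/1024+O(\eta)}\le\Theta.$$

**Exceptional primes.** We bound the remaining terms absolutely, using $a_p=a_p(rh,c)$.

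Fix integral equations for $S_0$ and for the union of the components of each type in each $S_\sigma$. Call $p\in\mathcal P$ *exceptional* for $(h,c)$ if it divides a nonzero value of one of these polynomials at $(rh,c)$. Each $(h,c)$ has $O(1)$ exceptional primes.

Write $\mathbb E_{p\ne p'}a_pa_{p'}=A_0+A_1$, where $A_1$ collects the pairs containing an exceptional prime. By Hölder's inequality and Lemma 5.2,
$$\sum_{h,c}A_1^4\ll P^{-3+\varepsilon}\,\mathbb E_{p\ne p'}\sum_{h,c}(a_pa_{p'})^4\ll P^{-3+\varepsilon}(L/P^2)^{2n}P^{2n-10}\ll\Theta P^{-1+O(\eta)}.$$

If $(rh,c)\notin S_{n-1}$, then only exceptional primes can have level below $n$. Such a point contributes $O(A_1(A_1+P^{-n})^3)$ to the remaining terms. By Hölder, these points total $O(\Theta P^{-1/4+O(\eta)})$.

**Points of $S_\sigma\setminus S_{\sigma-1}$.** Such a point $(rh,c)$ contributes $O(A_0^4+A_1^4)$, and $A_0\ll P^{-\sigma}$. It remains to sum $A_0^4$. The case $\sigma=0$ gives $O(1)$.

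- *Type 1.* By (P), the total is $O(L^{2\sigma+n-13/2+\varepsilon}P^{-4\sigma})=O(\Theta P^{-1+O(\eta)})$.

- *Type 2.* For fixed $c$, Lemma 5.2 gives
$$\sum_hA_0^4\ll P^{-2\sigma}\,\mathbb E_{p\ne p'}\sum_h(a_pa_{p'})^2\ll P^{-2\sigma}(L/P^2)^nP^{2n-12}=\Theta P^{-2\sigma}.\tag{5.4}$$
By (P) there are $O(L^{\sigma-1/2+\varepsilon})$ values of $c$. The total is $O(\Theta P^{-1+O(\eta)})$.

- *Type 3.* The value $c=0$ is covered by (5.4). A nonzero $c$ determines $\ell$, which confines $h$ to a subspace of codimension $2$. Each class modulo $pp'$ then contains $O((L/P^2)^{n-2})$ values of $h$. This improves (5.4) by the factor $(L/P^2)^{-2}$. The possible $c$ lie on an irreducible nonlinear cone of dimension at most $\sigma+1$, so by (S) they number $O(L^{\sigma+\varepsilon})$. Since $\sigma\le3$, the total is
$$\ll\Theta(L/P^2)^{\sigma-2}P^\varepsilon\ll\Theta P^{\eta+O(\kappa)}.$$

This proves (5.2), and with it Theorem 3. ∎

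## 6. Quintics

Let $f=x^5+a_1x^4+\dots+a_5$ have height at most $H$ and Galois group $A_5$. Let $\theta$ be a root and $K=\mathbb Q(\theta)$. Write $\Delta(f)=y^2$ and $\operatorname{Disc}K=d^2$ with $y,d>0$. Then $d\le y\ll H^4$.

We use three further known results.

- There are $O(X^{199/200+\varepsilon})$ quintic $A_5$-fields of discriminant at most $X$ ([ST, §§2–3]; see also [EPW, §5]).
- There are $O(X)$ quartic fields of absolute discriminant at most $X$ ([Bh05], [CDO]).
- **(D)** Let $F\in\mathbb Z[x_1,x_2,x_3]$ be absolutely irreducible of bounded degree. Let $T$ be the largest value of a monomial of $F$ at $(B_1,B_2,B_3)$, and put $\Upsilon=\exp\sqrt{\log B_1\log B_2\log B_3/\log T}$. Apart from $O(T^\varepsilon\Upsilon^2)$ points, the integer zeros with $|x_i|\le B_i$ are zeros of $O(T^\varepsilon\Upsilon)$ polynomials of bounded degree coprime to $F$. This is due to Salberger and Browning ([Br, Lemma 1], [CD23, Theorem 2.5]).

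### 6.1 A geometric sieve

We need a version of the Ekedahl sieve for composite moduli, as in Bhargava's Case III [Bh25].

**Lemma 6.1.** *Let $G_1,\dots,G_j\in\mathbb Z[x_1,\dots,x_k]$ have no common nonconstant factor and not all be zero. Suppose their number and degrees are bounded and their heights are $H^{O(1)}$. Let $H^{O(1)}\ge L_1\ge\dots\ge L_k\ge1$.*

*Consider the integer points with $|x_i|\le L_i$ at which all $G_i$ are divisible by some squarefree $C\ge C_0$ that is coprime to the gcd of all the coefficients. Their number is*
$$\ll H^\varepsilon L_1\cdots L_k\,(C_0^{-1}+L_k^{-1}).$$

*Proof.* Induct on $k$, reading $L_0^{-1}=0$. For $k=0$ we must have $C=1$, so the bound holds.

For $k\ge1$ put $x'=(x_1,\dots,x_{k-1})$. The ideal of the $G_i$ contains a nonzero polynomial $G(x')$ of bounded degree and height $H^{O(1)}$. Points with $G(x')=0$ contribute $O(L_1\cdots L_{k-1})$. Otherwise $C\mid G(x')$ has $O(H^\varepsilon)$ possible values.

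Write $C=C_1C_2$, where $C_2$ collects the primes modulo which every $G_i(x',\cdot)$ is the zero polynomial. Suppose $C_2\asymp D$. Apply induction to the coefficients of the $G_i$ in $x_k$. This gives $O(H^\varepsilon L_1\cdots L_{k-1}(D^{-1}+L_{k-1}^{-1}))$ choices of $x'$.

Then $x_k$ lies in $O(H^\varepsilon)$ classes modulo $C_1$, which gives $O(H^\varepsilon(1+L_k\min(1,D/C_0)))$ choices. Multiply, and sum over dyadic $D$. ∎

Define the subdiscriminant
$$\Delta_1(f)=\sum_i\Delta\big(f/(x-\theta_i)\big)=\det(\operatorname{Tr}\theta^{i+j})_{0\le i,j\le3},$$
where the $\theta_i$ are the roots. It has degree $6$ in the $a_i$.

In characteristic $0$ or $p>5$, the equations $\Delta=\Delta_1=0$ define the threefold $\mathcal V$ of quintics with at most three distinct roots. Each component of $\mathcal V$ contains all $(x-\alpha)^5$, so none lies in a hyperplane.

If a prime $p>5$ divides $d$, it is tamely ramified and $v_p(d^2)\in\{2,4\}$. So $f\bmod p$ lies on $\mathcal V$. The product of these primes is $\gg d^{1/2}$. We will apply Lemma 6.1 to $\Delta$ and $\Delta_1$ with $C_0\asymp d^{1/2}$.

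### 6.2 The case $d\le H^{2.005}$

We count fields and then generators, as in [LT] and [Bh25]. Let $d\asymp D$, and put $E=H^{0.001}(1+H/D^{1/2})$.

There are $O(H^3)$ tuples $(a_1,\dots,a_4)$ for which $\Delta$ and $\Delta_1$ have a common factor as polynomials in $a_5$. They contribute $O(H^{3.5+\varepsilon})$ by (BP), since $\Delta$ has nonsquare leading coefficient $5^5$. By Lemma 6.1, every other tuple gives $O(H^\varepsilon(1+H/D^{1/2}))$ polynomials.

We may therefore discard any $O(H^4/E)$ tuples, at a cost of $O(H^{3.999+\varepsilon})$. We discard two families.

- Those $f$ whose roots all exceed $E$ in modulus. For these, $E<H$ and $a_4\ll H/E$.
- Those $f$ with $f\equiv(x-u)^5\pmod v$ for some $u$ and some $E<v\le H$. Their tuples number $\ll\sum_{v>E}v(H/v)^4\ll H^4/E$.

Fix $K$. Since the Mahler measure of $f$ is $O(H)$, the root $\theta$ lies in one of $O(H^\varepsilon)$ boxes $\{|\theta_i|\le B_i\}$ with $B_i\ge1$ and $\prod B_i\ll H$. Let $\Gamma$ be the $\mathbb Q$-span of the algebraic integers in such a box. It contains $1$.

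Suppose $k=\dim\Gamma\ge3$. Then $\Gamma\cdot\Gamma$ spans $K$. Otherwise some $\beta\Gamma$ with $\beta\neq0$ would be trace-orthogonal to $\Gamma$, forcing $2k\le5$.

Let $w_1,\dots,w_k$ attain the successive minima $\lambda_1,\dots,\lambda_k\le1$ of $\mathcal O_K$ for the box. Complete them to a basis of $K$ by products $w_iw_j$. The determinant of the conjugates of this basis gives $d\ll\lambda_1\cdots\lambda_k\prod B_i^2$. So the box contains $\ll(\lambda_1\cdots\lambda_k)^{-1}\ll H^2/d$ algebraic integers.

Suppose instead that $\dim\Gamma=2$, and write $\Gamma\cap\mathcal O_K=\mathbb Z+\mathbb Z\theta_0$. If $\theta=u+v\theta_0$, then $f\equiv(x-u)^5\pmod v$ and $v^{10}\le y$. For undiscarded $f$ we have $|v|\le E$, and some conjugate of $\theta$ has modulus at most $E$. This leaves $O(E^2)$ choices.

The total is $\ll H^\varepsilon D^{1.99}(H^2/D+E^2)\ll H^{3.993}$.

### 6.3 The denominator of $\Delta_1/y$

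From now on $d>H^{2.005}$, so we may take $C_0=H$ in Lemma 6.1. Consider the condition
$$g(r)\equiv0\pmod{m^2},\qquad g'(r)\equiv0\pmod m.\tag{6.1}$$
It depends only on $r\bmod m$.

Suppose an irreducible $g\in\mathbb Z[x]$ of degree at least $2$, with root $\xi$, satisfies (6.1). Then $g(r)/(m(\xi-r))$ is an algebraic integer. It has order $m$ modulo the usual ring of discriminant $\Delta(g)$ attached to $g$. Hence
$$m^2\operatorname{Disc}\mathbb Q(\xi)\mid\Delta(g).\tag{6.2}$$

**Lemma 6.2.** *If $m$ is the denominator of $\Delta_1(f)/y$, then $f$ satisfies (6.1) for some $r$. In particular, $m\le y/d\ll H^{1.995}$.*

*Proof.* The matrix $(\operatorname{Tr}\theta^{i+j})_{0\le i,j\le4}$ has cokernel isomorphic to $\mathcal B=\mathbb Z[x]/(f,f')$. Let $e_5\mid\dots\mid e_1$ be its invariant factors. Their product is $y^2$.

The minor $\Delta_1$ is divisible by $y^2/e_1$. So $m^2$ divides the denominator of $(y/e_1)^2=e_2\cdots e_5/e_1$, and hence divides $e_1/e_2$.

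The ideal $e_2\mathcal B$ is a cyclic group of order $e_1/e_2$. Multiplication by $x$ acts on it as an integer $r$, and $f(r)\equiv f'(r)\equiv0\pmod{e_1/e_2}$. ∎

Put $\eta=10^{-5}$.

### 6.4 The case $m\le H^\eta$

Fix $m$. Then $z=m\Delta_1/y$ is an integer with $|z|\le H^{3.996}$, and
$$F:=\Delta z^2-m^2\Delta_1^2=0.$$
We slice $V$ into planes and, as in [CD23], first exclude troublesome lines.

Call a line in $V$ *square* if $\Delta$ restricts to a nonzero square on it over $\mathbb C$. Its closure is a pencil $B\cdot\langle u,v\rangle$, where $u,v$ are coprime forms of some degree $e\ge1$ and $\deg B=5-e$.

For a square line, the map $u/v$ has even total ramification over each point. So it has at most $e-1$ branch points. Up to automorphisms of the source, there are finitely many maps with given branch points. Such maps therefore form a family of dimension at most $e+2$, and the pencils $\langle u,v\rangle$ a family of dimension at most $e-1$.

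Thus square lines form a family of dimension at most $4$. Planes containing one form a family of dimension at most $7$, while all planes form a family of dimension $9$.

The top-degree form of $\Delta$ is $a_1^2\Delta(a_1x^4+\dots+a_5)$, which has degree $8$ and is not a square. So we can fix a rational $2$-dimensional subspace $\Pi\subset W$ with two properties.

- The top form is not a square on $\Pi$ over $\mathbb C$.
- Outside a proper closed set of translates of $\Pi$, the polynomials $\Delta$ and $\Delta_1$ are coprime on the translate, and it contains no square line.

Our box is covered by $O(H^3)$ integral translates of $\Pi$, of which $O(H^2)$ are exceptional. Cover the exceptional ones by lines in a fixed direction at which the top form takes a nonsquare value. By (BP), they contribute $O(H^{3.5+\varepsilon})$.

On any other translate, $F$ is absolutely irreducible. Apply (D) with $B_1=B_2\asymp H$ and $B_3=H^{3.996}$. Then $T\asymp H^{15.992}$. Since $3.996/15.992<0.4999^2$, we have $\Upsilon\ll H^{0.4999}$.

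Eliminating $z$ gives $O(H^\varepsilon\Upsilon)$ irreducible plane curves of bounded degree. Each contains $O(H^{1/2+\varepsilon})$ of our polynomials, by (P) if it is not a line and by (BP) if it is. So each translate contributes $O(H^{0.9999+\varepsilon})$. The total over all translates and all $m$ is $O(H^{3.99992})$.

### 6.5 The case $m>H^\eta$

Replace $m$ by a divisor that is either a prime exceeding $H^\eta$ or lies in $(H^\eta,H^{2\eta}]$. Condition (6.1) persists. Suppose $m\asymp M$, where $H^\eta\le M\ll H^{1.995}$. There are $O(M^2)$ pairs $(m,r\bmod m)$. We consider only those arising from some $f$.

The $g\in\mathrm{Pol}_4(\mathbb Z)$ satisfying (6.1) form a lattice $\Lambda$ of index $m^3$. Let its successive minima be $\lambda_1\le\dots\le\lambda_5$. Our $f$ lie in one coset of $\Lambda$.

This coset contains $(x-r)^2$ times every monic cubic. So $\Delta_1$ does not vanish identically on it modulo any $p>5$. In a reduced basis, Lemma 6.1 bounds the number of $f$ by
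$$H^\varepsilon\prod_{i\le4}\Big(1+\frac H{\lambda_i}\Big)\ll H^\varepsilon\Big(1+\frac{H^2}{\lambda_1^2}+\frac{H^3\lambda_4\lambda_5}{m^3}+\frac{H^4\lambda_5}{m^3}\Big).\tag{6.3}$$

**The first two terms.** They are negligible if $M\ll H^{2\eta}$, so let $m$ be prime. We claim that for $\lambda\le M^{1/2}$, the number of pairs with $\lambda_1\le\lambda$ is
$$\ll H^\varepsilon(\lambda^{3/2}M+\lambda^4+\lambda^8/M^2).$$

Take a primitive $g\in\Lambda$ of height at most $\lambda$. If $r$ is a root modulo $m$ of a repeated factor of $g$, that factor has degree at most $2$ and height $O(\lambda^{1/2})$. This gives $O(\lambda^{3/2}M)$ pairs.

Otherwise $m$ divides the discriminant of the radical of $g$, so $g$ determines $O(1)$ pairs. There are $O(\lambda^4)$ choices of $g$ that are not irreducible quartics.

By (6.2), the irreducible quartics define $O(\lambda^6/M^2)$ fields. Each field contains $O(\lambda^{2+\varepsilon})$ possible roots. Indeed, a root is determined by numerator and denominator ideals of norm $O(\lambda)$, together with one of $O(\lambda^\varepsilon)$ units. This proves the claim.

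It follows that $\sum\lambda_1^{-2}\ll H^\varepsilon M$. So the first two terms of (6.3) total $O(H^\varepsilon(M^2+H^2M))=O(H^{3.996})$.

**The last two terms.** Let $g_1,g_2,g_3$ be a reduced basis of $\{g\in\mathrm{Pol}_2(\mathbb Z):m\mid g(r)\}$. Their lengths $\rho_1\le\rho_2\le\rho_3$ have product $\asymp m$. The six products $g_ig_j$ lie in $\Lambda$ and span $\mathrm{Pol}_4$. Hence
$$\lambda_4\ll\rho_2\rho_3\asymp m/\rho_1,\qquad\lambda_5\ll\rho_3^2.$$

Suppose first that the forms $g_1,g_2$ are coprime. Then their multiples already span $\mathrm{Pol}_4$, so $\lambda_5\ll m/\rho_1$. By the divisor bound applied to $g_1(r)$, there are $O(\rho^3M^{1+\varepsilon})$ pairs with $\rho_1\le\rho$. Since $\rho_1\ll M^{1/3}$, the last two terms total
$$O\big(H^\varepsilon(H^3M^{1/3}+H^4M^{-1/3})\big).$$

Suppose instead that $g_1,g_2$ share a primitive linear form $\ell$, of height $w$. Put $m'=\gcd(\ell(r),m)$ and $m''=m/m'$. Then
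$$\mathbb Zg_1+\mathbb Zg_2=\ell\cdot\{\ell_1\in\mathrm{Pol}_1(\mathbb Z):m''\mid\ell_1(r)\},$$
and this lattice has determinant $\asymp w^2m''$. So $\rho_3\asymp m'/w^2$ and $\rho_1\gg w$.

Given $\ell$ and $m''$, there are $O(M)$ pairs $(m,r)$, because $r$ is determined modulo $m'$. Together they contribute
$$\ll H^\varepsilon\Big(\frac{H^3M}{w^5m''^2}+\frac{H^4}{w^4m''^2}\Big)\tag{6.4}$$
to the last two terms of (6.3).

By (6.1), $m'^2$ divides the nonzero integer $\operatorname{Res}(f,\ell)$, which is $O(Hw^5)$. So $M\ll H^{1/2}w^{5/2}m''$, and the first term of (6.4) sums to $O(H^{3.5+\varepsilon})$. The second term, summed over $wm''>M^{1/20}$, gives $O(H^{4+\varepsilon}M^{-1/40})$.

Finally, suppose $wm''\le M^{1/20}$. Here we count $f$ directly instead of using (6.3). We have $m'\gg M^{19/20}$, so for each $\ell$ the resultant $\operatorname{Res}(f,\ell)$ takes $O(Hw^5M^{-19/20})$ values. Summing over $\ell$, we find that $f$ lies on one of $O(HM^{-3/5})$ hyperplanes.

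A hyperplane contains no component of $\mathcal V$, and its reduction modulo $p>5$ is not contained in $\mathcal V$. So Lemma 6.1 gives $O(H^{3+\varepsilon})$ polynomials on each hyperplane, and $O(H^{4+\varepsilon}M^{-3/5})$ in all.

Every contribution in §§6.2–6.5 is $O(H^{4-\eta/40+\varepsilon})$. This proves Theorem 4 and completes the proof of Theorem 1. ∎
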